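\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}

\title{Existence and non-existence of critical exponents\\ in continuum percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} We study the critical Boolean model in high dimension $d$, when the radius has the pure power-law tail $wr^{-\alpha}$ with $w$ small. Let $\pi(r)$ be the probability that the component of the origin reaches distance $r$. For $2d-2<\alpha<3d-12$, we prove that $\pi(r)=r^{-a+o(1)}$, where $a>2$ solves $a^2+(\alpha/2-d+3)a=d-2$. For an interval of values of $\alpha$ below $2d-2$, we prove that there is no such exponent: $\log\pi(r)/\log r$ oscillates forever between two explicit values. The same dichotomy holds for the volume of the component.

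\section{Introduction}

\paragraph{The Boolean model.} Fix a dimension $d$, an intensity $\lambda>0$ and a law $\nu$ on $(0,\infty)$. Take a Poisson process of pairs $(x,r)$ with intensity $\lambda\,dx\,\nu(dr)$, and let $\Sigma\subset\R^d$ be the union of the open balls $B(x,r)$. A chain is a finite sequence of distinct balls of the process in which consecutive balls meet. For two sets, $A\lr A'$ means that they meet or are joined by a chain. General references are \cite{MR,LP}.

\paragraph{Percolation in the Boolean model.} Let $\cC$ be the component of the origin in $\Sigma$, let $|\cC|$ be its volume, and let $\lambda_c$ be the intensity above which $\cC$ is unbounded with positive probability. Gou\'er\'e \cite{G} proved that $\lambda_c>0$ as soon as $\nu$ has a moment of order $d$. Gou\'er\'e and Th\'eret \cite{GT} showed that, when the probability of crossing large annuli tends to $0$, the diameter of $\cC$ and $|\cC|^{1/d}$ have a moment of order $s$ exactly when $\nu$ has a moment of order $d+s$. This applies to every $\lambda<\lambda_c$ if $\nu$ has a moment of order $5d-3$ \cite{DRT}, and also for all but countably many power laws \cite{DT}. Thus, below $\lambda_c$, the size of $\cC$ can be read off from the tail of $\nu$.

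This paper asks the same question at $\lambda=\lambda_c$. There we set
$$
\pi(r)=\P(0\lr\partial B(0,r)),\qquad a(r)=-\frac{\log\pi(r)}{\log r},\qquad v(n)=-\frac{\log\P(|\cC|\ge n)}{\log n}.
$$
A basic postulate of scaling theory is that such quantities converge. Their limits are the one-arm exponent and the volume exponent. For Bernoulli percolation in high dimension, the limits exist and take the mean-field values $2$ and $1/2$ \cite{HS,BA,KN}. In the continuum, Heydenreich, van der Hofstad, Last and Matzke proved the following (see Proposition 1.1 and Theorems 1.2 and 1.3 in \cite{HHLM}).

\begin{theorem}\label{t:HHLM}
Let $\beta_c$ be the critical intensity when all radii equal $1$, and let $\tau_c(x)=\P(B(0,1)\lr B(x,1))$ at that intensity. For $d$ large, there is no percolation at $\beta_c$, and $\beta_c^2\,(\tau_c*\tau_c*\tau_c)(0)\le e^{-cd}$ for an absolute constant $c>0$.
\end{theorem}

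Extensions to marked models, which again lead to mean-field exponents, are in \cite{DH,CD}. We show that a rare power-law tail changes the picture completely. Throughout, $\nu$ is the law on $[1,\infty)$ given by
$$
\nu(\{1\})=1-w,\qquad \nu((r,\infty))=w\,r^{-\alpha}\quad(r\ge1),
$$
and we put
$$
p=\alpha/2-d+4,\qquad q=3d-12-\alpha .
$$
In both theorems below, $d$ is larger than an absolute constant, $0<w\le w_0(d,\alpha)$, and $\lambda=\lambda_c$.

\begin{theorem}\label{t:exist}
Let $2d-2<\alpha<3d-12$, and let $a>2$ be the positive root of
$$
a^2+(\alpha/2-d+3)\,a=d-2 .
$$
Then $a(r)\to a$ and $v(n)\to a/(a+2)$.
\end{theorem}

For instance, $\alpha=2d$ gives $a=(\sqrt{4d+1}-3)/2$. Our main result is that the exponents cease to exist below $2d-2$.

\begin{theorem}\label{t:osc}
Let $2d-5/2\le\alpha\le 2d-2-1/d$. Then neither $a(r)$ nor $v(n)$ converges. The lower and upper limits of $a(r)$ are
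$$
a_-=2+\frac{q}{q+4p}\qquad\mbox{and}\qquad a_+=2+\frac{q\,(q+4p-3)}{q+pq+4p^2},
$$
and those of $v(n)$ are $a_-/(a_-+2)$ and $a_+/(a_++2)$.
\end{theorem}

For $\alpha=2d-5/2$ and large $d$, $a_-$ is close to $3$ while $a_+$ is about $4d/15$. The law $\nu$ contains no oscillation; the model produces it by itself. We know of no earlier example of independent percolation on Euclidean space, defined by a pure power law, in which a critical exponent is shown not to exist. Our proofs do not cover $\alpha<2d-5/2$ or $2d-2-1/d<\alpha\le2d-2$.

Here is the mechanism, in heuristic terms. A ball of radius $s$ is $\kappa(s)\approx s^{d-2}\pi(s)$ times more likely than a unit ball to be connected to a distant point. Balls of radius about $s$ begin to appear on connections of length $L(s)\approx s^{\alpha/2}/\kappa(s)$. They then act as branch points, and force $\pi(L(s))$ to be at most of order $1/\kappa(s)$. So a large value of $\pi$ at one scale causes a small value at a much larger scale. This delayed feedback has a power-law solution, which is stable for $\alpha>2d-2$ and unstable for $\alpha<2d-2$.

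Several tools are borrowed. The tree bounds and the lower bound on pivotal probabilities follow Aizenman and Newman \cite{AN}. The induction on scales, which compares the two-point function with a random walk, is in the spirit of Duminil-Copin, Markar, Panis and Slade \cite{DMPS}. Hutchcroft \cite{H} lets a cut-off grow with the scale in long-range percolation. The entropy bound is due to Dewan and Muirhead \cite{DM}, and was applied to the mean-field one-arm exponent in \cite{DM,EGPS}. The quantity $\kappa$ is an analogue of the capacity of Asselah, Schapira and Sousi \cite{ASS}.

\paragraph{} Section \ref{s:thm} deduces Theorems \ref{t:exist} and \ref{t:osc} from a rigorous form of the feedback relation, Proposition \ref{p:main}. Section \ref{s:prop} proves that proposition.

\section{Proof of Theorems \ref{t:exist} and \ref{t:osc}}\label{s:thm}

From now on $d$ is large and $2d-5/2\le\alpha<3d-12$, so that $p\ge11/4$ and $0<q/p\le0.37d$. We write $O(x)$ for a quantity bounded in absolute value by $d^kx$, where $k$ is an absolute constant. Put
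$$
\eps_0=e^{-\sqrt d/10},\qquad b=\alpha w\lambda_c,\qquad \Pi(x)=-\log\pi(e^x)-2x .
$$
Since $\lambda_c\le\beta_c/(1-w)$, $b$ tends to $0$ with $w$. Given a function $G:[0,\infty)\to\R$, define
$$
Z(y)=py+G(y)-\tfrac12\log b,\quad T(y)=qy-3G(y)+\log b,\quad \Gamma(x)=0\vee\sup\{T(y):Z(y)\le x\}.
$$

\begin{prop}\label{p:main}
Let $w$ be small enough. For every $\eps\in(0,\eps_0]$ there are a locally bounded function $G$ and a constant $C$ such that, for all $x\ge0$ and $n\ge1$,
\begin{gather}
\Gamma((1-\eps)x)\le\Pi(x)+\eps x+C,\qquad \Pi(x)\le G(x)+\eps x+C,\label{e:R1}\\
G(x)\le\sup_{x'\ge x}\,[\Gamma(x')-(d-5)(x'-x)]+\eps x+C,\label{e:R2}\\
\P(|\cC|\ge n)\le Ce^{\eps x}\big(e^{2x}/n+e^{-2x-\Gamma(x)}\big),\label{e:R3}\\
\E\big(|\cC|\wedge e^{(4+\eps)x+\Gamma(x)}\big)\ge e^{(2-\eps)x}/C.\label{e:R4}
\end{gather}
For $\eps=\eps_0$, the constant $C$ does not depend on $w$.
\end{prop}

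\subsection{The one-arm exponent in Theorem \ref{t:exist}}

Here $p>3$. Let $\underline g$ and $\bar g$ be the lower and upper limits of $G(x)/x$. By \eqref{e:R1}, $\underline g\ge-2\eps$. The function $f(g)=(q-3g)/(p+g)$ is decreasing, and the definition of $\Gamma$ gives
$$
f(\bar g)\le\liminf\Gamma(x)/x\le\limsup\Gamma(x)/x\le f(\underline g)^+<d-5 .
$$
Hence $\underline g\ge f(\bar g)-O(\eps)$ by \eqref{e:R1}, and $\bar g\le f(\underline g)^++\eps$ by \eqref{e:R2}. If $f(\underline g)<0$, then $\underline g\le\eps$ and so $f(\underline g)\ge-O(\eps)$. In all cases, therefore,
$$
(p+\underline g)\,\bar g\le q-3\underline g+O(\eps),\qquad (p+\bar g)\,\underline g\ge q-3\bar g-O(\eps).
$$
Subtracting gives $(p-3)(\bar g-\underline g)=O(\eps)$. Let $g_*>0$ be the fixed point of $f$. It follows that $G(x)$, $\Gamma(x)$ and $\Pi(x)$ all equal $g_*x+O(\eps x/(p-3))$ for large $x$. As $\eps$ is arbitrary, $a(r)\to2+g_*$. Since $q+2p=d-4$, the equation $g_*^2+(p+3)g_*=q$ is the stated equation for $a=2+g_*$.

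\subsection{The one-arm exponent in Theorem \ref{t:osc}}

Here $3-p\ge1/(2d)$. We first remove $b$ by a translation. Put
$$
x_0=\frac{|\log b|}{q+4p-4},\qquad g_0=\tfrac12|\log b|-(p-1)x_0>0,
$$
and translate the graphs of $G$, $\Gamma$ and $\Pi$ by the vector $(x_0,g_0)$, keeping their names. Then, for $y\ge x_0$,
$$
Z(y)=py+G(y),\qquad T(y)=qy-3G(y),\qquad\Gamma(x)=g_0\vee\sup\{T(y):Z(y)\le x\}.
$$
For $x\ge x_0\vee(C/\eps)$, \eqref{e:R1} and \eqref{e:R2} give
\begin{equation}\label{e:sys}
\Gamma((1-\eps)x)-4\eps x\le G(x)\le\sup_{x'\ge x}\,[\Gamma(x')-(d-5)(x'-x)]+2\eps x .
\end{equation}

Set $\Lambda=q+4p-3$. For $g\ge g_0$, set $x_1=4g/q\ge x_0$, $x_2=g+px_1$ and $x_3=g+px_2$. Let $\phi_g$ be the continuous function that equals $g$ up to $x_2$, has slope $q/p$ on $[x_2,x_3]$, and is constant afterwards. Direct computation gives
$$
\phi_g(x_3)=\Lambda g,\qquad \Lambda x_1-x_3=(3-p)(q+4p-4)\,g/q\ge g/(2d).
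$$
Let $\mathcal H(g,\eps')$ be the statement that $G(y)\ge\min(g,(qy-g)/3)-\eps'y$ for all $y\ge x_0$.

\begin{lemma}\label{l:period}
Let $g\ge g_0$ and $\eps\le\eps'=O(\eps_0)$. Assume $\mathcal H(g,\eps')$, and assume \eqref{e:sys} for $x\ge x_1$. Then
\begin{align}
\Gamma(x),\,G(x)&\le g+(q/p)(x-x_2)^++O(\eps'x)&&\mbox{for }x\ge x_1,\label{e:up}\\
\Gamma(x),\,G(x)&\ge\phi_g(x)-O(\eps'x)&&\mbox{for }x\ge x_2+O(\eps'g),\label{e:low}
\end{align}
and $\mathcal H(g',4\eps)$ holds for some $g'=\Lambda g+O(\eps'g)$.
\end{lemma}

\paragraph{Proof.} For $y\le x_1$, the assumption gives $T(y)\le g+O(\eps'g)$. For $y\ge x_1$ it gives $G(y)\ge g-\eps'y$, and so $T(y)\le g+(q/p)(Z(y)-x_2)+O(\eps'Z(y))$. This proves \eqref{e:up} for $\Gamma$. Since $q/p\le0.37d$, \eqref{e:sys} then gives it for $G$.

In particular $G=g+O(\eps'g)$ on $[x_1,x_2]$. As $y$ runs through this interval, the point $(Z(y),T(y))$ follows the sloping part of the graph of $\phi_g$, up to $O(\eps'g)$. This proves \eqref{e:low} for $\Gamma$, and \eqref{e:sys} gives it for $G$.

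Let $x_4=(x_3+\Lambda x_1)/2$. On $[x_1,x_4]$ we now have $T(y)\le qy-3\phi_g(y)+O(\eps'g)$, with equality on $[x_1,x_2]$. The function $qy-3\phi_g(y)$ increases to $\Lambda g$ on $[x_1,x_2]$. It has the negative slope $-(3-p)q/p$ on $[x_2,x_3]$, and it is at most $\Lambda g-g/8$ on $[x_3,x_4]$. Thus $g'=\sup_{y\le x_4}T(y)$ equals $\Lambda g+O(\eps'g)$, and this supremum is approached at points $y=x_2+O(\eps'g)$. By \eqref{e:up}, such points satisfy $Z(y)\le x_3+O(\eps'g)\le(1-\eps)x_4$. So \eqref{e:sys} gives $G(y)\ge g'-4\eps y$ for $y\ge x_4$. For $y\le x_4$, we have $G(y)=(qy-T(y))/3\ge(qy-g')/3$. \qed

\paragraph{} Take first $\eps=\eps_0$. For $w$ small we have $x_0\ge C/\eps_0$. Then \eqref{e:sys} holds on $[x_0,\infty)$, and it implies $\mathcal H(g_0,4\eps_0)$. The error in the last assertion of Lemma \ref{l:period} does not depend on $\eps'$, so the lemma can be iterated. This produces levels $g_{n+1}=(\Lambda+O(\eps))g_n$. Let $\phi$ be the continuous function made of plateaus at the levels $g_n$, ending at $(1+4p/q)g_n$ and joined by segments of slope $q/p$. By \eqref{e:up}, \eqref{e:low} and \eqref{e:R1},
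\begin{equation}\label{e:profile}
G(x),\ \Gamma(x),\ \Pi(x)=\phi(x)+O(\eps x)\quad\mbox{for large }x .
\end{equation}

Now take any $\eps<\eps_0$. By \eqref{e:R1} and \eqref{e:profile}, the new function $G$ is at least the old one minus $O(\eps_0x)$ for large $x$. So it satisfies $\mathcal H(g_n,O(\eps_0))$ for large $n$. Iterating Lemma \ref{l:period} from such a level gives \eqref{e:profile} with the new $\eps$ and new levels.

Up to $O(\eps)$, the ratio $\phi(x)/x$ oscillates between $g/x_2=a_--2$ and $\Lambda g/x_3=a_+-2$. Letting $\eps\to0$ gives the lower and upper limits of $a(r)$.

\subsection{The volume exponent}

In both cases we have found, for arbitrarily small $\eps'\ge\eps$, a non-decreasing $d$-Lipschitz function $\phi$ such that $\Gamma(x)$ and $\Pi(x)$ equal $\phi(x)+O(\eps'x)$ for large $x$. Put $n(x)=e^{4x+\phi(x)}$. By \eqref{e:R3},
$$
n(x)\,\P(|\cC|\ge n(x))\le e^{2x+O(\eps'x)} .
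$$
Integrating, $\E(|\cC|\wedge n(x))\le e^{2x+O(\eps'x)}$. Apply \eqref{e:R4} at a point $x+O(\eps'x)$ large enough that its right side is twice this bound. Subtracting the two expectations gives $e^{O(\eps'x)}n(x)\P(|\cC|\ge n(x))\ge e^{2x}$. Therefore
$$
v(n(x))=\frac{2x+\phi(x)}{4x+\phi(x)}+O(\eps')=\frac{a(e^x)}{a(e^x)+2}+O(\eps').
$$
As $n(\cdot)$ is continuous and increasing, this completes the proof of Theorems \ref{t:exist} and \ref{t:osc}. \qed

\section{Proof of Proposition \ref{p:main}}\label{s:prop}

We approach the critical model through an increasing sequence of subcritical models with bounded radii, which we call a flow. Section \ref{s:flows} gives estimates valid for any flow, and Section \ref{s:first} constructs one. Sections \ref{s:cap} to \ref{s:lower} deduce the proposition from a flow, with an error $\eps$ that depends on its step size. Section \ref{s:second} constructs flows with arbitrarily small steps.

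\subsection{Preliminary results}

A model is now described by a finite measure $\mu$ on $[1,\infty)$. The balls $W=B(x,r)$ have intensity $dx\,\mu(dr)$, also written $\mu(dW)$. Fix a reference radius $\ell\ge1$ and put
$$
h(A,A')=\P(A\lr A'),\qquad h_{t,u}(x)=h(B(0,t),B(x,u)),\qquad H(t,u)=\int h_{t,u},
$$
$$
\tau=h_{\ell,\ell},\qquad H(t)=H(t,\ell),\qquad\chi=H(\ell,\ell),\qquad \pi_\ell(t)=h(B(0,\ell),\partial B(0,t)).
$$
Indices and primes on a measure are inherited by these quantities. We write $D=d-4$, so that $\alpha\ge2D+5.5$. For $f\ge0$, $\rho\in[1,\infty]$ and $m\ge0$, let
$$
\|f\|_\rho=\sup_y\int_{B(y,\rho)}f,\qquad\|f\|^{(m)}=\int f(x)\cosh(mx_1)\,dx .
$$

We use the following facts repeatedly. A set that meets $B(x,t)$ also meets $B(y,1)$ for all $y$ in some unit ball contained in $B(x,t+1)$. Moreover $|A+B(0,\theta t)|\le\theta^d|A+B(0,t)|$ for any set $A$ and $\theta\ge1$ \cite{Kn}. Hence
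\begin{equation}\label{e:cover}
h_{t,u}\le C\,\one_{B(0,t+1)}*h_{1,u},\qquad H(\theta t,u)\le\theta^dH(t,u).
\end{equation}
Couple two models, and consider the first ball of a chain that is not common to both. The Mecke formula and the BK inequality \cite{vdB} give
\begin{equation}\label{e:link}
h(A,A')\le h'(A,A')+\int h'(A,W)\,h(W,A')\,(\mu-\mu')^+(dW).
\end{equation}
Considering all such balls gives the series obtained by iterating \eqref{e:link}. Finally, if $f$ is radial and $|y|\ge2\rho$, then
\begin{equation}\label{e:iso}
\int_{B(y,\rho)}f\le C(\rho/|y|)^{d-1}\int_{B(0,|y|+\rho)}f .
\end{equation}
Consequently $\|f*f\|_\rho\le C\sum_{i\ge0}2^{-i(d-1)}\|f\|_{2^i\rho}^2$.

Suppose that $\mu$ has bounded support and $\chi<\infty$. Let $\partial_sH(t_1,t_2)$ be the derivative of $H(t_1,t_2)$ when $\mu$ moves in the direction $\delta_s$. By Russo's formula, it is the integral over $x_1,x_2$ of the probability that adding $V=B(0,s)$ creates a connection between $A_1=B(x_1,t_1)$ and $A_2=B(x_2,t_2)$. By the BK inequality it is at most $H(s,t_1)H(s,t_2)$. For a converse, define measures on radii and on balls by
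$$
\tilde\mu_i(dr)=\frac{H(r,t_i)\,\mu(dr)+\delta_{t_i}(dr)}{H(s,t_i)},\qquad\omega_i(dx\,dr)=h_{s,r}(x)\,dx\,\tilde\mu_i(dr).
$$

\begin{lemma}\label{l:piv}
For any measurable set $\cN$ of balls,
$$
1-\frac{\partial_sH(t_1,t_2)}{H(s,t_1)H(s,t_2)}\le\omega_1(\cN)+\omega_2(\cN)+\iint_{\cN^c\times\cN^c}h(W_1,W_2)\,\omega_1(dW_1)\,\omega_2(dW_2).
$$
\end{lemma}

\paragraph{Proof.} Let $\mathcal K$ be the union of $A_1$ and the balls connected to it. Given $\mathcal K$, the balls that miss $\mathcal K$ form a Poisson process, so we may take them from an independent copy of the model. Suppose that a chain joins $A_1$ to $V$ in the first copy, and that a chain joins $A_2$ to $V$ in the second. Count $A_i$ as a member of the $i$-th chain. Then $V$ is pivotal unless some member $W_2$ of the second chain meets $\mathcal K$. In that case $W_2$ is joined in the first copy to a member $W_1$ of the first chain, by balls outside that chain. So either one of the two chains has a member in $\cN$, or there is such a pair in $\cN^c\times\cN^c$. Bound these events by the Mecke formula and the BK inequality, and integrate over $x_1,x_2$. The atom $\delta_{t_i}$ accounts for the member $A_i$. \qed

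\begin{lemma}\label{l:ent}
Let $\mu'=f\mu$ with $0\le f\le1$, where $\mu'$ has bounded support and $\chi'<\infty$. Put $I(\mu'|\mu)=\int(1-f(r))^2H'(r)\,\mu(dr)$. Every event $E$ determined by the cluster of $B(0,\ell)$ satisfies $\P(E)\le2\P'(E)+2I(\mu'|\mu)$.
\end{lemma}

\paragraph{Proof.} At a finite cluster, the likelihood ratio of the two laws is the product of $f$ over its balls, times $\exp\int(1-f)\,\mu(dW)$. The integral is over the balls that meet the cluster or $B(0,\ell)$. By the Mecke formula, the relative entropy is $\int(f\log f+1-f)H'\,d\mu\le I(\mu'|\mu)$. Relative entropy dominates the squared Hellinger distance, and hence $(\sqrt{\P(E)}-\sqrt{\P'(E)})^2$. \qed

\subsection{Estimates along a flow}\label{s:flows}

Let $b\le1$ and $\sigma(dr)=b\,r^{-\alpha-1}\one_{r>1}dr$. In this subsection $\sigma$ may also be truncated at some radius. Let $\gamma$ be a probability measure on $[1,\ell]$. Fix $\Delta\le e^{-\sqrt d}$ and put
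$$
\eta=\Delta^{1/2},\qquad\zeta=\Delta^{1/4},\qquad\zeta'=\Delta^{1/8}.
$$
A \emph{flow} is a finite or infinite sequence of measures with $1\le\chi_k<\infty$, of the form
$$
\mu_k^+=\mu_k+a_k\gamma,\qquad\mu_{k+1}=\mu_k^++\sigma|_{(S_k,S_{k+1}]} .
$$
Here $\mu_0$ is carried by $[1,S_0]$, with $S_0\ge\ell$ and $c\gamma\le\mu_0\le C\delta_1+\sigma$. We require:
\begin{itemize}
\item[(F1)] $|a_k\chi_k-\Delta|\le5\Delta^2$ and $\chi_k/2\le S_{k+1}^4\le2\chi_k$, also for the last index of a finite flow;
\item[(F2)] $\chi_{k+1}\ge(1+\Delta-5\Delta^2)\chi_k$;
\item[(F3)] $\|\tau_{k+1}-\tau_k^+\|^{(m)}\le\Delta^2\chi_k/S_{k+1}$ whenever $m\le1/S_{k+1}$ and $\|\tau_k\|^{(m)}\le2\chi_k$.
\end{itemize}
Put $R_k=\sqrt{\chi_k}$, and note that $\sum_{j\ge k}a_j\le2/\chi_k$. Constants $C,c$ and the meaning of ``large'' may depend on $d,\alpha,\Delta,\ell,\gamma$ and $\mu_0$. They do not otherwise depend on $b$, nor on the length of the flow.

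\begin{lemma}\label{l:walk}
(a) There are numbers $m_k\ge cR_k^{-1-O(\eta)}$ such that $\|\tau_k\|^{(m_k)}\le(1+\eta)\chi_k$.

(b) For each $\theta>0$, we have $\|\tau_k\|_\rho\le\theta\chi_k$ as soon as $R_k\ge C_\theta\,\rho^{1+O(\eta)}$.
\end{lemma}

\paragraph{Proof.} Let $P_k=\tau_k/\chi_k$, a radial probability density. Iterating \eqref{e:link} gives $\tau_k^+\le\sum_{i\ge1}a_k^{i-1}\tau_k^{*i}$. With (F1)--(F3), we get $\chi_{k+1}=(1+\Delta+O(\Delta^2))\chi_k$ and
\begin{equation}\label{e:step}
P_{k+1}\le(1-\Delta)P_k+\Delta P_k^{*2}+O(\Delta^2)\sum_{i\ge1}2^{-i}P_k^{*i}+(\tau_{k+1}-\tau_k^+)/\chi_k .
\end{equation}

(a) Under $\mu_0$, the length of the longest chain from a fixed ball has an exponential tail, by Theorem 3 in \cite{GT}. So the claim holds for $k=0$ with some $m_0\le1/(2R_0)$. If it holds for $k$ with $m_k\le1/(2R_k)$, then \eqref{e:step} gives $\|P_{k+1}\|^{(m_k)}\le1+\eta(1+\Delta+O(\eta\Delta))$. Now $\cosh(\theta z)-1\le\theta^2(\cosh z-1)$ for $\theta\le1$. So we can take $m_{k+1}=m_k(R_k/R_{k+1})^{1+O(\eta)}\le1/(2R_{k+1})$.

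(b) Let $f_k(\xi)=\int(1-\cos\xi x_1)P_k$. By \eqref{e:step}, the probability densities $P_{k+1}$ and $(1-\Delta)P_k+\Delta P_k^{*2}$ differ by $O(\Delta^2)$ in $L^1$. Hence $f_{k+1}=f_k+\Delta f_k(1-f_k)+O(\Delta^2)$. A lower bound on $f_k(\xi)$ that lies in $[\eta/4,\eta]$ therefore improves by a factor $1+\Delta-O(\eta\Delta)$ at the next step. Also $f_k(\xi/2)\ge f_k(\xi)/4$, and $f_0(\xi_0)\ge\eta$ for some $\xi_0$. By induction on $i$, we get $f_k(2^{-i}\xi_0)\ge\eta$ once $R_k\ge2^{i(1+O(\eta))}R_0$.

If $f_k(\xi)\ge\eta$, then $P_k$ has mass at least $\eta/4$ outside $B(0,\sqrt\eta/\xi)$. A ball that does not contain $0$ has mass at most $1/2$. Thus $\|P_k\|_\rho\le1-\eta/4$ once $R_k\ge C\rho^{1+O(\eta)}$.

Apply this at radius $K\rho$, with $K$ large. By \eqref{e:iso}, $\|P_k^{*2}\|_\rho\le(1-\eta/4)\|P_k\|_\rho+CK^{1-d}$. So \eqref{e:step} gives
$$
\|P_{k+1}\|_\rho\le(1-\eta\Delta/8)\|P_k\|_\rho+CK^{-1/2}\qquad\mbox{once }R_k\ge C(K\rho)^{1+O(\eta)} .
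$$
Choose $K$ according to $\theta$, and iterate a number of times that depends only on $\theta$ and $\Delta$. \qed

\begin{lemma}\label{l:ball}
Let $\mu\le\mu_n^+$ be carried by $[1,S]$, and let $t,S\le2R_n$. Let $\|\cdot\|$ be either $\|\cdot\|_\rho$, or $\|\cdot\|^{(m)}$ with $m\le1/S$. In the second case put $\rho=\infty$ and assume $t,u\le S$. Then
\begin{equation}\label{e:ball}
\|h_{t,u}\|\le C(t\wedge\rho)^d+C\bar\kappa(t)\big(\|h_{\ell,u}\|+u^d+(\rho\wedge S)^{2.51}\big),
\end{equation}
where $\bar\kappa(t)=t^{d-2+O(\eta)}\pi_\ell(t)+t^{0.51d}$. Moreover $\bar\kappa(t)\le Ct^{D+O(\eta)}$.
\end{lemma}

\paragraph{Proof.} For bounded $t$, use \eqref{e:cover}. Let $t$ be large. Choose $j\le n$ with $R_j\ge t^{1-O(\eta)}$, $R_j\le t$ and $m_jt\ge t^\eta$. Then $S_j\ge t^{0.49}$ and $\mu_n^+-\mu_j\le2\chi_j^{-1}\gamma+\sigma|_{(S_j,\infty)}$. By \eqref{e:cover},
\begin{equation}\label{e:ent0}
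I(\mu_j|\mu_n^+)\le C/\chi_j+C\chi_j\int_{S_j}^\infty r^d\sigma(dr)\le C/\chi_j .
\end{equation}
Lemmas \ref{l:ent} and \ref{l:walk}(a) now give $\pi_\ell(t)\le Ct^{-2+O(\eta)}$, which is the bound on $\bar\kappa$.

Call a ball blue if it belongs to the $\mu_j$-model, and red otherwise. On a chain from $B(0,t)$ to $B(x,u)$, let $W$ be the first red ball that is not contained in $B(0,3t)$. The part of the chain before $W$ joins $W$ to $B(0,t)$, and it contains a blue connection from $W$ to $B(0,3t)$. If there is no such $W$, then a blue connection joins $B(0,3t)$ to $B(x,u)$. Write $h^j$ for connection probabilities under $\mu_j$. By the BK inequality,
$$
h_{t,u}\le h^j_{3t,u}+\int k_r*h_{r,u}\;(\mu-\mu_j)^+(dr),
$$
where $k_r\le h^j_{3t,r}$ for all $r$, and $k_r\le\pi_\ell(t)$ for $r\le\ell$. By \eqref{e:cover} and Lemma \ref{l:walk}(a), the integral of $h^j_{3t,r}(x)e^{|x|/t}$ over $|x|\ge3(3t+r)$ is at most $Ct^{-2}$, for every $r$. Hence
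$$
\|h_{t,u}\|\le C(t\wedge\rho)^d+Cu^d+C\bar\kappa(t)\|h_{\ell,u}\|+C\int_{[t^{0.49},S]}(t+r)^d\|h_{r,u}\|\,\sigma(dr).
$$
(We may write $t\wedge\rho$ because $\|h_{t,u}\|_\rho\le C\rho^d$ always.)

We may assume $\|h_{\ell,u}\|<\infty$. Then $Q=\sup_{r\le S}r^{2.51-d}\|h_{r,u}\|$ is finite. Since $\alpha\ge2d-2.5$, the last term above is at most $CQt^{0.51d}$, which is less than $Qt^{d-2.51}/2$ for large $t$. Taking the supremum over $t\le S$ gives $Q\le C(\|h_{\ell,u}\|+u^d+(\rho\wedge S)^{2.51})$. Substituting this back gives \eqref{e:ball}. \qed

\paragraph{} Call $\mu$ \emph{balanced} if $H(1,1)<\infty$ and $\mu$ is carried by $[1,2H(1,1)^{1/3.9}]$. We always have $H(u)\ge c(u^d\vee\chi)$. For balanced $\mu$, Lemma \ref{l:ball} therefore gives
\begin{equation}\label{e:bal}
H(t,u)\le Ct^d+C\bar\kappa(t)H(u),\qquad\mbox{and}\qquad H(r,u)\le Cr^{D+0.1}H(u)\ \mbox{ for $r$ in the support of $\mu$}.
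\end{equation}

\begin{lemma}\label{l:mass}
Let $\mu\le\mu_n^+$ be carried by $[1,S]$. Then $\|\tau\|_\rho\le C\rho^{2+O(\eta)}+C(\rho\wedge S)^{2.51}$. For $t,u\le2R_n$,
\begin{equation}\label{e:crude}
h_{t,u}(x)\le C(tu)^d(1+|x|)^{4-d},\qquad\mbox{and}\qquad\|h_{t,u}\|_\rho\le C(tu)^D\rho^{2.52}\ \mbox{ if }t,u\le4\sqrt\rho .
\end{equation}
\end{lemma}

\paragraph{Proof.} Adding $a_n\gamma$ at most doubles $\|\tau\|_\rho$, so for the first claim we may assume $\mu\le\mu_n$. Let $\Psi(\rho)=\rho^{2+\eta'}+(\rho\wedge S)^{2.51}$, where $\eta'$ is twice the $O(\eta)$ of Lemma \ref{l:walk}(b). Let $M=\sup_\rho\|\tau\|_\rho/\Psi(\rho)$, which is finite, and suppose that $M$ is large. By \eqref{e:ball} and the consequence of \eqref{e:iso},
$$
\|h_{\ell,r}*h_{r,\ell}\|_\rho\le Cr^{2d}(1\wedge\rho/r)^{d-1}+Cr^{2D+O(\eta)}M^2\Psi(\rho)^2\qquad(r\le S\wedge S_n).
$$
Integrate this against $(\mu-\mu_j)^+$, and use \eqref{e:link} with $\mu'=\mu\wedge\mu_j$. For $j<n$ we get
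$$
\|\tau\|_\rho\le\|\tau_j\|_\rho+C_1\Psi(\rho)+C_1M^2\Psi(\rho)^2/\chi_j ,
$$
with $C_1\ge1$. For $j=n$ the first term alone suffices.

If $\chi_n\le M\Psi(\rho)/2$, then $\|\tau\|_\rho\le M\Psi(\rho)/2$. Otherwise let $j$ be the first index with $\chi_j\ge4C_1M\Psi(\rho)$, or $j=n$ if there is none. Then $M\Psi(\rho)/2\le\chi_j\le8C_1M\Psi(\rho)$. As $M$ is large, Lemma \ref{l:walk}(b) gives $\|\tau_j\|_\rho\le\chi_j/(32C_1)$. In all cases $\|\tau\|_\rho\le(M/2+C_1)\Psi(\rho)$, and so $M\le2C_1$. Thus $M$ is bounded.

The first bound in \eqref{e:crude} follows from $\|\tau\|_\rho\le C\rho^3$, \eqref{e:iso} and \eqref{e:cover}. The second follows by applying \eqref{e:ball} to each of the two radii. \qed

\paragraph{} We can now bound the error in Lemma \ref{l:piv}. Put $\Phi(z)=\max(z^D,z^{0.6d})$.

\begin{lemma}\label{l:tri}
Let $\mu\le\mu_n^+$ and $s\le2R_n$. Let $\tilde\mu_1,\tilde\mu_2$ be any measures on $[1,2R_n]$ such that
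$$
\tilde\mu_i([r,2r])\le M_i\,r^{-2D-5.3}\,\Phi(r/s)\qquad\mbox{for all }r\ge1 .
$$
Let $\omega_i=h_{s,r}(x)\,dx\,\tilde\mu_i(dr)$ and $\cN=\{B(x,r):r>s,\ |x|\le r^{2.05}\}$. Then
$$
\omega_i(\cN)\le CM_is^{-0.1},\qquad\iint_{\cN^c\times\cN^c}h\,d\omega_1\,d\omega_2\le CM_1M_2s^{-0.1}.
$$
\end{lemma}

\paragraph{Proof.} Split the radii into dyadic blocks $[t,2t]$. The hypothesis implies
$$
\tilde\mu_i([t,2t])\le M_i(st)^{-D}(s\vee t)^{-5.3}(1\vee s/t)^{D/2}.
$$
By \eqref{e:crude}, a block with $t\ge s$ contributes at most $CM_it^{-5.3+2.05\times2.52}\le CM_it^{-0.1}$ to $\omega_i(\cN)$.

In the double integral, suppose first that both centers lie in $B(0,s^{2.05})$. Then both radii are at most $s$. By symmetry, consider blocks $t_1\le t_2$. Bound the factor $h_{s,r_2}$ in $\omega_2$ by $1$, and integrate over the second center and then the first, using \eqref{e:crude}. The result is at most
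$$
C\,\tilde\mu_1([t_1,2t_1])\,\tilde\mu_2([t_2,2t_2])\,(t_1t_2)^D(st_1)^Ds^{10.34}\le CM_1M_2s^{-0.26},
$$
and there are at most $C(1+\log s)^2$ pairs of blocks.

Suppose next that the farther center has norm in $[\rho,2\rho]$, with $\rho\ge s^{2.05}$. Then $s\vee t_i\le C\rho^{1/2.05}$. By \eqref{e:crude}, the relevant $\omega_i$-mass is at most $CM_i(1\vee s/t_i)^{D/2}\rho^{2.52}$. The average of $h(W_1,W_2)$ over the direction of the farther center is at most $C(t_1t_2)^d\rho^{4-d}$. The product is at most $CM_1M_2\rho^{10+2d/2.05-d}\le CM_1M_2/\rho$. Sum over the blocks and over dyadic $\rho$. \qed

\paragraph{} For an infinite flow, monotone convergence extends Lemmas \ref{l:ball}--\ref{l:tri} to every $\mu\le\lim\mu_k$ with bounded support, with no restriction involving $R_n$. Likewise \eqref{e:ent0} holds with $\lim\mu_k$ in place of $\mu_n^+$.

\subsection{Construction of a first flow}\label{s:first}

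Let $\mu_*=\lambda_c\nu$. Its part above radius $1$ is $\sigma$, with $b=\alpha w\lambda_c$. A \emph{critical flow} is an infinite flow of balanced measures that increases to $\mu_*$ and has the following property.
\begin{itemize}
\item[(F4)] If $\mu\le\mu_*$ is balanced, $\chi$ is large and $H(t)\ge t^{D+5.4}$, then $\int\partial_sH(t,\ell)\,\gamma(ds)\ge(1-\Delta^2)H(t)\chi$.
\end{itemize}

\begin{lemma}\label{l:first}
For $w$ small, there is a critical flow with $\ell=1$, $\gamma=\delta_1$ and $\Delta=e^{-\sqrt d}$, whose constants do not depend on $w$.
\end{lemma}

\paragraph{Proof.} For bounded radii, $\chi$ is finite below the critical intensity and diverges at it \cite[Chapter 3]{MR}. Fix $\beta_0<\beta_c$ such that $\mu_0=\beta_0\delta_1$ has $\chi_0\ge1\vee\beta_c^{-1}$. Put $S_0=1$, $a_k=\Delta/\chi_k$ and $S_{k+1}=\chi_k^{1/4}$. For the moment, $b$ is a free small parameter. We assume that $\mu_0,\dots,\mu_n$ is a flow, and check (F3) and (F2) for $k=n$.

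For $m$ as in (F3), $\|\tau_n^+\|^{(m)}\le3\chi_n$. Two applications of \eqref{e:ball} give $\|h_{t,u}\|^{(m)}\le C(tu)^{D+O(\eta)}\chi_n$ under $\mu_n^+$, for $t,u\le S_{n+1}$. Iterating \eqref{e:link},
\begin{equation}\label{e:F3}
\|\tau_{n+1}-\tau_n^+\|^{(m)}\le\chi_n\sum_{i\ge1}\Big(C\chi_n\int_{S_n}^\infty r^{2D+O(\eta)}\sigma(dr)\Big)^i\le\chi_n\sum_{i\ge1}\big(CbS_{n+1}^{-1.4}\big)^i .
\end{equation}
For $b$ small, this gives (F3) and $\chi_{n+1}<\infty$.

Let $\mu\le\mu_n^+$ be balanced, with $\chi\ge1/\beta_c$. Apply Lemma \ref{l:piv} with $s=t_1=t_2=1$ and the set $\cN$ of Lemma \ref{l:tri}. The measure $\tilde\mu_i$ has an atom at $1$ of mass at most $2\beta_c$. By \eqref{e:bal}, the rest of $\tilde\mu_i$ satisfies the hypothesis of Lemma \ref{l:tri} with $M_i=Cb$. The error in Lemma \ref{l:piv} is therefore at most $4\beta_c^2\tau^{*3}(0)+Cb$.

The difference $\tau(x)-\tau_c(x)$ is at most the probability that a ball of radius larger than $1$ meets $B(0,K)$, plus the probability that critical unit balls join $B(0,1)$ to $\partial B(0,K)$. By Theorem \ref{t:HHLM}, this gives $\tau\le\tau_c+o(1)$ as $b\to0$, uniformly in $x$, $n$ and $\mu$. Also $\tau\le C(1+|x|)^{4-d}$. By dominated convergence and Theorem \ref{t:HHLM}, the error is at most $4e^{-cd}+o(1)\le\Delta^2/2$. Integrating from $\mu_n$ to $\mu_n^+$ gives (F2).

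So the flow is infinite. The same argument gives (F4), with the limit of the flow in place of $\mu_*$. Indeed, for $t_1=t>1$, the only new term in $\tilde\mu_1$ is the atom at $t$. It satisfies the hypothesis of Lemma \ref{l:tri} with $M_1=t^{D+5.3}/H(t)\le H(t)^{-0.1/(D+5.4)}$, which is small when $\chi$ is large.

Write the limit as $\beta_*(b)\delta_1+\sigma$. It does not percolate, since $\pi_1(t)\to0$. Now truncate $\sigma$ at $S_k$ and run the same construction. The first $k$ steps are unchanged. We thus obtain a measure with bounded radii and $\chi=\infty$ that is dominated by $\mu_k+2\chi_k^{-1}\delta_1$. Any strictly larger multiple of it percolates. Since $k$ is arbitrary, $\theta(\beta_*(b)\delta_1+\sigma)$ percolates for every $\theta>1$.

Finally, by \eqref{e:link} and \eqref{e:cover}, each $\chi_k$ depends continuously on $b$. As $\sum a_k$ converges uniformly, $\beta_*$ is continuous, with values in $[\beta_0,\beta_c]$. So there is $\lambda\in(0,2\beta_c)$ with $\lambda(1-w)=\beta_*(\alpha w\lambda)$. For $b=\alpha w\lambda$ the limit of the flow is $\lambda\nu$, and the previous paragraph shows that $\lambda=\lambda_c$. \qed

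\subsection{The capacity of a ball}\label{s:cap}

Until the end of Section \ref{s:lower}, fix any critical flow. For $R\ge R_0$, let $\mu_R$ be the first $\mu_k$ with $R_k\ge R$, and define $H_R,\chi_R,m_R,S_R$ accordingly. Thus $\chi_R\asymp R^2$ and $S_R\asymp\sqrt R$, where $\asymp$ means equality up to constants. When a scale $R$ is given, $X\lesssim Y$ means $X\le CR^{O(\eta)}Y$.

Let $R(t)$ be the first $R_k$ for which $H_k(t)\ge t^{D+5.4}$. Define
$$
\kappa(t)=\frac{H_{R(t)}(t)}{R(t)^2},\qquad L(t)=\big(b\,t^{-\alpha}\kappa(t)^2\big)^{-1/2},\qquad g(R)=1\vee\sup\{b\,s^{-\alpha}\kappa(s)^3:L(s)\le R\}.
$$

\begin{lemma}\label{l:cap}
For balanced $\mu\le\mu_*$ and all $R,t,u$,
\begin{equation}\label{e:FL}
H(t,u)\le H_R(t,u)+CR^{-2}H_R(t)\,H(u).
\end{equation}
Moreover $\kappa(t)R(t)^2\asymp t^{D+5.4}$ and $c\le\kappa(t)\le C\bar\kappa(t)$, where $\bar\kappa$ is computed under $\mu_*$. Finally,
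\begin{equation}\label{e:kappa}
H_R(t)\le C\kappa(t)(R\vee R(t))^2,\qquad\mbox{and}\qquad H_R(t)\gtrsim\kappa(t)R^2\ \mbox{ if }R\ge R(t).
\end{equation}
\end{lemma}

\paragraph{Proof.} Apply \eqref{e:link} with $\mu'=\mu_R$. The part of $(\mu-\mu_R)^+$ that comes from $\gamma$ contributes at most $2R^{-2}H_R(t)H(u)$. By \eqref{e:bal}, the other part contributes at most
$$
CH(u)\int_{S_R}^\infty\big(r^d+r^{D+0.1}H_R(t)\big)r^{D+0.1}\sigma(dr)\le CH(u)\big(1+S_R^{-5}H_R(t)\big).
$$
This proves \eqref{e:FL}, since $H_R(t)\ge cR^2$. Taking $u=\ell$ gives the upper bound in \eqref{e:kappa}. It also gives $H_{k+1}(t)\le CH_k(t)$, whence $\kappa(t)R(t)^2\asymp t^{D+5.4}$. Since $D+5.4>d$, \eqref{e:bal} at scale $R(t)$ gives $\kappa\le C\bar\kappa$.

For $R_k\ge R(t)$ and $k$ large, (F4) gives $H_{k+1}(t)\ge(1+\Delta-O(\Delta^2))H_k(t)$. As $\chi_{k+1}=(1+\Delta+O(\Delta^2))\chi_k$, the lower bound in \eqref{e:kappa} follows. \qed

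\paragraph{} From $c\le\kappa(t)\le Ct^{D+O(\eta)}$ and $\alpha\ge2D+5.5$, we deduce
\begin{equation}\label{e:scales}
ct^{2.6}\le R(t)\le Ct^d,\qquad L(t)\ge ct^{2.74},\qquad\frac{L(t)^2}{R(t)^2}\ge\frac{c\,t^{0.09}}{b}\ge cL(t)^{0.18/\alpha},\qquad g(R)\le CR^{0.37d}.
\end{equation}
The next quantity measures how much the balls of radius about $r$ contribute to $H_R(s)$:
$$
N_R(r,s)=b\,r^{-\alpha}H_R(s,r)H_R(r)/H_R(s).
$$
Let $J_R=\{r\in(\ell,S_R]:L(r)>R^{1+\zeta}\}$. These are the radii that do not yet matter at scale $R$.

\begin{lemma}\label{l:prod}
Let $s=\ell$, or let $s$ satisfy $R\ge L(s)\vee R(s)$. Then $N_R(r,s)\lesssim b\,r^{-0.1}+R^2/L(r)^2$ for $r\le S_R$. In particular $\int_{J_R}N_R(r,s)\,dr/r\le CR^{-\zeta}$.
\end{lemma}

\paragraph{Proof.} By \eqref{e:bal}, $H_\rho(t,u)\le Ct^{D+O(\eta)}H_\rho(u)$ whenever $\rho\ge ct^2$. We use this and \eqref{e:kappa} throughout.

Let $s=\ell$. Then $H_R(r)^2/\chi_R$ is at most $C\kappa(r)^2R^2$ if $R\ge R(r)$, and it is $\lesssim r^{D+5.4}r^D$ otherwise.

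In the other case, suppose first that $R(r)\le R(s)$. By \eqref{e:FL} at scale $R(s)$,
$$
H_R(s,r)\lesssim s^D\kappa(r)R(s)^2+\kappa(s)\kappa(r)R^2 .
$$
Here $s^DR(s)^2\asymp s^{2D+5.4}/\kappa(s)\le\kappa(s)L(s)^2\le\kappa(s)R^2$. So $N_R(r,s)\lesssim R^2/L(r)^2$.

Suppose now that $R(r)>R(s)$, and put $\rho=R\wedge R(r)$. By \eqref{e:FL} at scale $R(r)$ if $\rho<R$, and directly if $\rho=R$,
$$
H_R(r,s)\lesssim r^D\kappa(s)\rho^2+\one_{\rho<R}\,\kappa(r)H_R(s).
$$
Since $H_R(r)\le Cr^{D+5.4}R^2/\rho^2$, these two terms give the two terms of the claim.

For $r\in J_R$, we have $R^2/L(r)^2\le R^{-2\zeta}$ and $br^{-0.1}\le CR^{-0.18/\alpha}$ by \eqref{e:scales}. This gives the last statement. \qed

\subsection{Upper bounds}

Removing a small fraction of the balls of a single size makes the critical model subcritical. We will choose that size so as to make the entropy cost in Lemma \ref{l:ent} as small as possible.

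\begin{lemma}\label{l:thin}
Let $R$ be large, and let $s\ge R^{300\zeta}$ satisfy $L(s)\le R^{1-\zeta}$. Assume that
\begin{equation}\label{e:reg}
\kappa(r)/\kappa(s)\le s^{0.01}\Phi(r/s)\qquad\mbox{for all }r\in[1,S_R]\setminus J_R .
\end{equation}
Put $\theta=R^{\zeta-2}L(s)^2$ and $\mu'=\mu_*|_{[1,S_R]}-\theta\sigma|_{[s,2s]}$. Then $H'(r)\le2H_R(r)$ for all $r$, and $\|\tau'\|^{(m_R)}\le\chi_R$.
\end{lemma}

\paragraph{Proof.} For $0\le\vartheta\le\theta$, let $\mu^\vartheta=\mu_R-\vartheta\sigma|_{[s,2s]}$. It suffices to prove that $\chi^\theta\le\chi_R/8$. Indeed, we then have $\|\tau^\theta\|^{(m_R)}\le\chi^\theta+\eta\chi_R\le\chi_R/4$. Since $\mu'\le\mu^\theta+2\chi_R^{-1}\gamma$, both claims follow by iterating \eqref{e:link}. So assume, for a contradiction, that $\chi^\vartheta>\chi_R/8$ for all $\vartheta\le\theta$.

We first show that
\begin{equation}\label{e:keep}
H^\vartheta(s)\gtrsim\kappa(s)R^2 .
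\end{equation}
Let $\rho=R^{1-\zeta}$. By \eqref{e:scales}, $\rho\ge L(s)\ge R(s)$ and $2s\le S_\rho$. Consider $\mu''=\mu_\rho-\vartheta\sigma|_{[s,2s]}$. For $u\in\{\ell,s\}$, \eqref{e:link} and Lemma \ref{l:prod} give
$$
1-H''(u)/H_\rho(u)\le C\theta N_\rho(s,u)\lesssim\theta\big(1+\rho^2/L(s)^2\big)\le2R^{-\zeta}.
$$
Hence $\mu''$ is balanced and $H''(s)\gtrsim\kappa(s)\chi''$. Also $H''(s)\ge s^{D+5.4}$, by \eqref{e:scales}.

Now add a multiple of $\gamma$ to $\mu''$, until it becomes $\mu^\vartheta|_{[1,S_\rho]}$. Along the way, $\log\chi$ grows at rate at most $\chi$. By (F4), $\log H(s)$ grows at rate at least $(1-\Delta^2)\chi$. So $H(s)\gtrsim\kappa(s)\chi$ at the end. Adding the remaining radii can only increase $H(s)$, and it increases $\chi$ by at most $\int_{S_\rho}^{S_R}H_R^2\,d\sigma\le CR^4S_\rho^{-5}=o(R^2)$. This proves \eqref{e:keep}.

Next apply Lemma \ref{l:piv} to $\mu^\vartheta$, with a radius $s'\in[s,2s]$ and $t_1=t_2=\ell$. Take for $\cN$ the set of Lemma \ref{l:tri}, together with all balls whose radius is in $J_R$. By \eqref{e:keep} and Lemma \ref{l:prod}, these last balls have $\omega_i$-mass $\lesssim R^{-\zeta}$. For $r\notin J_R$ we have $R(r)\le CR^{1+\zeta}$, so
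$$
H^\vartheta(r)/H^\vartheta(s')\lesssim R^{2\zeta}\kappa(r)/\kappa(s).
$$
By \eqref{e:reg}, Lemma \ref{l:tri} applies to the restriction of $\tilde\mu_i$ to these radii, with $M_i=Cs^{0.02}$. The total error is thus less than $1/2$. Therefore
$$
-\frac{d\chi^\vartheta}{d\vartheta}\ge\tfrac12\sigma([s,2s])\,H^\vartheta(s)^2\gtrsim R^4/L(s)^2 .
$$
Integrating over $[0,\theta]$ gives $\chi_R\gtrsim R^{2+\zeta}$, which is false for large $R$. \qed

\begin{lemma}\label{l:upper}
For large $R$, there are $\bar R\in[R,R^{1+O(\zeta')}]$ and $\mu'\le\mu_*$ with bounded support such that
$$
\|\tau'\|^{(m_{\bar R})}\le C\bar R^2\qquad\mbox{and}\qquad I(\mu'|\mu_*)\le R^{-2+O(\zeta')}/g(R).
$$
\end{lemma}

\paragraph{Proof.} If $g(R)\le R^{1000d\zeta'}$, take $\mu'=\mu_R$ and use \eqref{e:ent0}. Otherwise put $\rho_i=R^{(1+3\zeta)^i}$. For $i\le d/\zeta'+1$ we have $\rho_i\le R^{1+O(\zeta')}$. By the bound on $g$ in \eqref{e:scales}, some $i\le d/\zeta'$ must satisfy $g(\rho_{i+1})\le R^{\zeta'}g(\rho_i)$. Put $\bar R=\rho_i^{1/(1-\zeta)}$, so that $\bar R^{1+\zeta}\le\rho_{i+1}$.

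Choose $s$ with $L(s)\le\rho_i$ and $bs^{-\alpha}\kappa(s)^3\ge g(\rho_i)/2$. The left side of the last inequality is at most $Cs^d$, so $s\ge cR^{1000\zeta'}$. For $r\in[1,S_{\bar R}]\setminus J_{\bar R}$, we have $br^{-\alpha}\kappa(r)^3\le Cg(\rho_{i+1})$. Hence $\kappa(r)/\kappa(s)\le CR^{\zeta'}(r/s)^{\alpha/3}$. As $0.6d\le\alpha/3\le D$, this gives \eqref{e:reg} at scale $\bar R$.

The measure $\mu'$ of Lemma \ref{l:thin} then satisfies
$$
I(\mu'|\mu_*)\le C\theta^2\,b\,s^{-\alpha}\kappa(s)\bar R^2+C\bar R^2\int_{S_{\bar R}}^\infty r^d\sigma(dr)\le\frac{C\bar R^{2\zeta-2}}{b\,s^{-\alpha}\kappa(s)^3}+C\bar R^{4-d/2}.
$$
The last term is negligible, since $g(R)\le CR^{0.37d}$. \qed

\subsection{Lower bounds}\label{s:lower}

\begin{lemma}\label{l:lower}
For large $t$,
$$
t^D/\kappa(t)\le t^{O(\zeta)}\sup_{\rho\ge t}\,g(\rho)\,(t/\rho)^{d-5}.
$$
In particular, $\kappa(t)\ge t^{0.62d}$.
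\end{lemma}

\paragraph{Proof.} We use a second moment argument under $\mu_R$, where $R=R(t)\le Ct^d$. Call a ball $B(x,r)$ \emph{allowed} if $r\le\ell$ or $L(r)\le R^\zeta\min(R,t+|x|)$. By \eqref{e:scales}, an allowed ball has $r\le(t+|x|)^{0.4}$.

\emph{Step 1: a local estimate.} For $\rho\ge t$, let $k_{\rho,r}(x)$ be the probability that $B(0,\ell)\lr B(x,r)$ using only balls $B(x',r')$ with $r'\le(2\rho+|x'|)^{0.4}$. This function is radial. For $|z|\le t$, the probability that allowed balls join $B(z,\ell)$ to $B(x,r)$ is at most $k_{\rho,r}(x-z)$. We claim that
\begin{equation}\label{e:local}
\int_{B(0,3\rho)}k_{\rho,r}\lesssim H_{\rho\wedge R}(r)\qquad\mbox{for }r\le(2\rho)^{0.4}.
\end{equation}
This is clear for $\rho\ge R$. Otherwise, choose $\rho'=\rho^{1+O(\eta)}\ge10\rho$ with $m_\rho\rho'\ge\rho^\eta$.

Consider first $\int_{B(0,\rho')}k_{\rho,\ell}$. By Lemma \ref{l:mass}, chains whose radii are all at most $\sqrt\rho$ contribute $\lesssim\rho^2$. Any other chain contains a ball with $|x'|\ge\rho^{1.25}/2$ and $r'\le|x'|$. By \eqref{e:crude}, such chains contribute at most
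$$
C\rho'^d\int_{|x'|\ge\rho^{1.25}/2}|x'|^{8-2d}\int_1^{|x'|}r'^{2d}\sigma(dr')\,dx'\le C\rho'^d\rho^{1.25(11-d)}\le C .
$$
So $\int_{B(0,\rho')}k_{\rho,\ell}\lesssim\rho^2$.

For general $r$, follow the chain from $B(x,r)$ to its first ball that is not in the $\mu_\rho$-model, as in \eqref{e:link}. Chains with no such ball contribute at most $H_\rho(r)$ to \eqref{e:local}. Those for which it is centered outside $B(0,\rho')$ contribute at most $C$, by Lemma \ref{l:walk}(a) and \eqref{e:cover}. If it is centered inside, then its radius is less than $S_\rho$, so it comes from $\gamma$. This case contributes at most $2\rho^{-2}H_\rho(r)\int_{B(0,\rho')}k_{\rho,\ell}$. We have proved \eqref{e:local}.

\emph{Step 2: first moment.} Let $Y_y$ be the volume of the set of $z\in B(0,t/2)$ such that allowed balls join $B(z,\ell)$ to $B(y,\ell)$. Fix $z$ and integrate over $y$. Without the restriction to allowed balls, we would get $\chi_R$. By Lemma \ref{l:prod}, chains that use a radius in $J_R$ account for at most $CR^{-\zeta}\chi_R$.

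On any other chain that uses a forbidden ball, let $B(x,r)$ be the first one. Then $t+|x|<\rho_r\le R$, where $\rho_r=R^{-\zeta}L(r)$. By \eqref{e:scales}, $r\le\rho_r^{0.4}$ and $R(r)\le\rho_r$. By \eqref{e:local} and \eqref{e:kappa}, these chains account for
$$
\lesssim\int\kappa(r)\rho_r^2\cdot\kappa(r)R^2\,\sigma(dr)\le R^{2-2\zeta}\log S_R .
$$
Hence $\int\E(Y_y)\,dy\ge ct^dR^2$.

\emph{Step 3: second moment.} Let $F_r(x)$ be the integral over $z\in B(0,t/2)$ of the probability that allowed balls join $B(z,\ell)$ to $B(x,r)$. Given two chains to $B(y,\ell)$, follow the second until it first uses a ball of the first, or reaches $B(y,\ell)$. The BK inequality gives
$$
\int\E(Y_y^2)\,dy\le\iint_{B(x,r)\ \mathrm{allowed}}F_r(x)^2H_R(r)\,dx\,(\mu_R+\delta_\ell)(dr).
$$
Consider the allowed balls with $\rho\le t+|x|<2\rho$, where $\rho\ge t$. They satisfy $R(r)\le CR^\zeta(\rho\wedge R)$. So $H_R(r)\le C\kappa(r)R^{2+2\zeta}$, and the integral in \eqref{e:local} is $\lesssim\kappa(r)\rho^2R^{2\zeta}$. Call that integral $m$. We have $F_r\le\one_{B(0,t)}*k_{\rho,r}$. On this shell, therefore, $\int F_r\le Ct^dm$, and $\sup F_r\le C(t/\rho)^{d-1}m$ by \eqref{e:iso}. Thus
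$$
\int\E(Y_y^2)\,dy\le R^{2+O(\zeta)}\,t^{d+4}\int\kappa(r)^3\sum_\rho(t/\rho)^{d-5}\,(\mu_R+\delta_\ell)(dr).
$$
The sum is over dyadic $\rho\ge t$, with $\rho\ge R^{-\zeta}L(r)/2$ when $r>\ell$. So the last integral is at most $R^{O(\zeta)}\sup_{\rho\ge t}g(\rho)(t/\rho)^{d-5}$.

If $Y_y>0$, then $B(0,t)\lr B(y,\ell)$. By the Cauchy--Schwarz inequality,
$$
\kappa(t)R^2=H_R(t)\ge\Big(\int\E(Y_y)\,dy\Big)^2\Big/\int\E(Y_y^2)\,dy .
$$
This proves the first claim. The second follows from $g(\rho)\le C\rho^{0.37d}$. \qed

\begin{lemma}\label{l:concl}
If there is a critical flow with parameter $\Delta$, then \eqref{e:R1}--\eqref{e:R4} hold with $\eps=\Delta^{1/10}$ and $G(x)=Dx-\log\kappa(e^x)$.
\end{lemma}

\paragraph{Proof.} With this $G$, we have $Z(y)=\log L(e^y)$ and $\Gamma(x)=\log g(e^x)$. Bounded values of $x$ are absorbed in $C$. The event $B(0,\ell)\subset\Sigma$ has probability at least $c$. By the FKG inequality, we may therefore replace the origin by $B(0,\ell)$ at the cost of constants. In particular $\pi\asymp\pi_\ell$. The volume of the cluster of $B(0,\ell)$ is comparable to that of its $\ell$-neighborhood, by the inequality from \cite{Kn} quoted before \eqref{e:cover}.

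Apply Lemma \ref{l:ent} to the measure of Lemma \ref{l:upper}. Under $\mu'$, the probability of reaching distance $\bar R^{1+\zeta}$ is smaller than any power of $R$. The probability of having volume at least $n$ is at most $C\bar R^2/n$. This gives the first half of \eqref{e:R1}, and \eqref{e:R3}. The second half of \eqref{e:R1} follows from $t^{0.62d}\le\kappa(t)\le C\bar\kappa(t)$. Lemma \ref{l:lower} gives \eqref{e:R2}.

For \eqref{e:R4}, let $R^{1+\zeta}=e^x$ and delete from $\mu_R$ the radii in $J_R$. Let $Y$ be the volume of $\{y:B(0,\ell)\lr B(y,\ell)\}$ in this model. Lemma \ref{l:prod} gives $\E(Y)\ge R^2/2$. As in Step 3 above,
$$
\E(Y^2)\le\int_{J_R^c}H_R(r)^3(\mu_R+\delta_\ell)(dr)\le R^{6+O(\zeta)}g(e^x).
$$
Conclude with the inequality $Y\wedge M\ge Y-Y^2/M$. \qed

\paragraph{} With Lemma \ref{l:first}, this proves Proposition \ref{p:main} for $\eps=\eps_0$, with $C$ independent of $w$.

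\subsection{Flows with arbitrarily small steps}\label{s:second}

In Lemma \ref{l:first}, $\Delta$ could not be taken arbitrarily small, because two chains that leave a unit ball meet with probability bounded away from $0$. For two long chains that leave a well-chosen large ball, this probability is small.

\begin{lemma}\label{l:second}
Let $w$ be as in Lemma \ref{l:first}. For every $\Delta\le e^{-\sqrt d}$, there is a critical flow with parameter $\Delta$.
\end{lemma}

\paragraph{Proof.} In this proof $\kappa$, $L$, $R(\cdot)$, $\mu_R$, $\eta$ and $\zeta$ refer to the flow of Lemma \ref{l:first}. Let $\varsigma=\limsup\log\kappa(r)/\log r$, which lies in $[0.62d,D+O(\eta)]$. Choose $\ell$ large with $\kappa(\ell)\ge\ell^{\varsigma-\eta}$. Then
\begin{equation}\label{e:ell}
\kappa(r)/\kappa(\ell)\le\ell^{O(\eta)}\Phi(r/\ell)\qquad\mbox{for }r\le\ell^{20d}.
\end{equation}
Let $\gamma$ be the normalized restriction of $\sigma$ to $[(1-\Delta^3/d)\ell,\ell]$.

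\emph{Proof of (F4).} Let $\mu\le\mu_*$ be balanced, and let $H(\ell,t)\ge t^{D+5.4}$. We let $\chi\to\infty$ with $\ell$ fixed. Then $t^{D+5.3}=o(H(1,t))$, uniformly in $\mu$ and $t$.

By \eqref{e:ell}, Lemma \ref{l:thin} applies with $s=\ell$ and $R=L(\ell)^2\le\ell^{4d}$. Use \eqref{e:link} with the resulting measure $\mu'$:
$$
H(1,t)\le H'(1,t)+\theta\sigma([\ell,2\ell])\,H'(1,2\ell)\,H(2\ell,t)+\int_{r>S_R}H'(1,r)H(r,t)\,\mu(dr).
$$
The first term is at most $C_\ell t^d=o(H(1,t))$. By \eqref{e:bal}, $H'(1,r)\le Cr^{d+0.1}$ for $r>S_R$, so the third term is at most $CS_R^{-1}H(1,t)$. The second term is at most $CR^\zeta H(\ell,t)/\kappa(\ell)$. Hence
$$
H(1,t)\le\ell^{O(\zeta)}H(\ell,t)/\kappa(\ell).
$$
For $r\le\ell^{20d}$, \eqref{e:FL} at scale $R(r)$ gives $H(r,t)\le C_\ell t^d+C\kappa(r)H(1,t)$. With \eqref{e:ell}, we obtain $H(r,t)/H(\ell,t)\le\ell^{0.01}\Phi(r/\ell)$. For larger $r$ in the support of $\mu$, \eqref{e:bal} bounds this ratio by $Cr^{D+0.1}\le Cr^{0.15}\Phi(r/\ell)$. The same bounds hold with $t=\ell$.

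Let $s$ be in the support of $\gamma$. By \eqref{e:cover}, $H(s,\cdot)\ge(1-\Delta^3)H(\ell,\cdot)$. So the measures $\tilde\mu_i$ of Lemma \ref{l:piv}, for $t_1=t$ and $t_2=\ell$, satisfy the hypothesis of Lemma \ref{l:tri} with $M_i=C\ell^{0.01}$. This includes their atoms, once $\chi$ is large. The constant in Lemma \ref{l:tri} is that of the first flow, so it does not depend on $\ell$. The error is therefore at most $C\ell^{-0.08}$, and (F4) holds if $\ell$ is large enough. We now fix $\ell$.

\emph{Construction of the flow.} Let $S$ be large. For $R=2S^{5/2}$, removing the radii above $S$ from $\mu_R$ lowers $H(1,1)$ by at most $CS^{-5.3}R^4=o(S^5)$, by \eqref{e:link} and \eqref{e:bal}. By monotonicity, $\mu_R|_{[1,S]}$ thus has $S^5\le H(1,1)<\infty$ for all large $R$.

Let $\chi(\theta)$ be the value of $H(\ell,\ell)$ under $\mu_R|_{[1,S]}-\theta\gamma$, for $0\le\theta\le S^{-4}$. The derivative of $1/\chi(\theta)$ is at most $1$, so $\chi(\theta)\ge1/(\theta+S^{-5})$. In particular these measures are balanced. By (F4), the derivative is then at least $1-\Delta^2$. Letting $R\to\infty$, we find that
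$$
1-\Delta^2\le S^{-4}\chi\le1+2\Delta^2\qquad\mbox{under }\mu_*|_{[1,S]}-S^{-4}\gamma .
$$
Take these measures with $S=S_k=S_0(1+\Delta)^{k/4}$. They increase to $\mu_*$, and they satisfy (F1) and (F2). The proof of \eqref{e:F3} used only \eqref{e:ball}, which the first flow provides for all $\mu\le\mu_*$. So \eqref{e:F3} holds with a constant that depends on $\ell$ but not on $S_0$. This gives (F3) when $S_0$ is large. \qed

\paragraph{Proof of Proposition \ref{p:main}.} Apply Lemma \ref{l:concl} to the flow of Lemma \ref{l:first} if $\eps=\eps_0$, and to the flow of Lemma \ref{l:second} with $\Delta=\eps^{10}$ otherwise. \qed

\end{document}
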